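\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\hGamma}{\widehat{\Gamma}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\Td}{\operatorname{Td}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\ord}{\operatorname{ord}}

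\begin{document}

\title[Shift operators and rigidity of Chern classes]
{Shift operators and rigidity of Chern classes in symplectic fibrations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct $K$-theoretic shift operators for symplectic fibrations over
spheres, with no torus action, and use them to prove a rigidity theorem for
Chern classes. If the fibre is a closed aspherical manifold and the base has
dimension at least three, then the components $\ch_k$ of the vertical Chern
character with $k$ odd come from the fundamental group. Consequently, every such
sphere of cohomologous symplectic forms is rationally trivial as a family of
stable almost complex structures. The proof compares the denominators of a
series related to the Gamma class with the $3$-primary exponent of $S^3$.
\end{abstract}

\maketitle

\section{Introduction}

Seidel \cite{Seidel} studied loops of Hamiltonian diffeomorphisms of a
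symplectic manifold $M$ by counting holomorphic sections of fibrations over
$S^2$. One of his conclusions is that the Maslov index of such a loop is zero if
$c_1(M)$ vanishes on $\pi_2(M)$. In other words, the first Chern class of the
vertical tangent bundle cannot vary in the direction of the base. Schwarz
\cite{Schwarz} and McDuff \cite{McDuff} proved analogous statements for the
symplectic class.

When the loop comes from a torus action, one can count sections equivariantly
with respect to the rotation of $S^2$. This gives the shift operators of
\cite{OP,BMO,MO}. Iritani \cite{Iritani} used them to prove the toric mirror
theorem. He also observed that they preserve the flat sections built from the
Gamma class
\begin{equation}\label{eq:Gamma}
\hGamma=\exp\Bigl(-\gamma c_1+\sum_{k\ge2}(-1)^k(k-1)!\,\zeta(k)\ch_k\Bigr),
\end{equation}
where $\gamma$ is Euler's constant. So the equivariant count involves all the
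Chern classes. This suggests that it should constrain the higher Chern classes
of symplectic fibrations, also when no torus acts. We prove such a constraint
in this paper.

Call a cohomology class on a connected space $X$ \emph{aspherical} if it is
pulled back along the classifying map $X\to K(\pi_1(X),1)$. If $X$ is itself
aspherical, that is, has contractible universal cover, then every class is
aspherical.

\begin{theorem}\label{thm:main}
Let $(M,\omega)$ be a closed connected symplectic manifold such that $[\omega]$
and the rational Chern classes of $M$ are aspherical. Let $P\to S^m$, $m\ge3$,
be a symplectic fibre bundle with fibre $(M,\omega)$, and let $T$ be its
vertical tangent bundle. Then $\ch_k(T)\in H^{2k}(P;\Q)$ is aspherical for every
odd $k$.
\end{theorem}

The classes $\ch_k$ with $k$ even are polynomials in the Pontryagin classes,
and so depend only on the smooth bundle. For aspherical manifolds their
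rigidity is the subject of the Novikov conjecture. Theorem \ref{thm:main}
treats the remaining half of the Chern character, and the two statements
combine as follows.

\begin{theorem}\label{thm:Novikov}
Let $(M,\omega)$ be a closed aspherical symplectic manifold whose fundamental
group satisfies the Novikov conjecture. Let $P\to S^m$, $m\ge3$, be a symplectic
fibre bundle with fibre $M$, and let $\rho\colon P\to M$ be the classifying map
of its universal cover. Then $c(T)=\rho^*c(TM)$ in $H^*(P;\Q)$. In particular,
all tautological classes of positive degree, obtained by integrating
polynomials in the $c_i(T)$ along the fibres, vanish.
\end{theorem}

The hypothesis holds, for instance, for every symplectic form on a torus or on
a closed manifold of non-positive curvature \cite{Kasparov}.

The next application concerns the space of symplectic forms. On an open
manifold, Gromov's $h$-principle \cite{Gromov} says that every family of
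non-degenerate $2$-forms is homotopic to a family of symplectic forms in a given
cohomology class. It is a basic problem to decide how much of this survives on
closed manifolds of dimension at least six; see \cite{Eliashberg}. For
aspherical manifolds and spheres of dimension at least three, we show that none
of it survives at the level of rational characteristic classes.

\begin{theorem}\label{thm:forms}
Let $(M,\omega)$ be as in Theorem \ref{thm:main}. Let $\omega_s$, $s\in S^m$,
$m\ge3$, be a family of symplectic forms in the class $[\omega]$ passing through
$\omega$. Let $T\to S^m\times M$ be the complex vector bundle defined by a
family of compatible almost complex structures. Then $T-\pr_M^*TM$ is a torsion
element of $K^0(S^m\times M)$.
\end{theorem}

For example, the $8$-torus carries a family of almost complex structures,
parametrized by $S^3$, which is not homotopic to a family compatible with any
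cohomologous symplectic forms, standard or not. The same is true of all its
non-zero multiples (\S\ref{subsec:example}).

The proof goes as follows. A general fibration has no rotational symmetry, so
we use finite-dimensional approximations of the Borel construction. We take a
$\PP^1$-bundle over $S^{m-2}\times\PP^r$ and map it to $S^m$ with some degree
$N_r\ne0$. The holomorphic lifts to $P$ form a closed manifold, which defines a
shift operator in \emph{integral} $K$-theory. We compute the Chern character of
its value on $1$ (Theorem \ref{thm:Seidel}). The non-aspherical part of
$\ch_k(T)$ appears there multiplied by $N_r\,g_k(z)$, where $z$ is the
hyperplane class of $\PP^r$ and
\begin{equation}\label{eq:g}
g_k(z)=\sum_{i\ge0}(-1)^i\,\frac{B_i\,B_{i+k-1}}{i+k-1}\,\frac{z^i}{i!}
\qquad(k\ge2).
\end{equation}
Here the $B_i$ are the Bernoulli numbers. For even $k$ this is a polynomial. For
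odd $k$ it is an infinite series with large denominators, which $N_r$ would have
to clear. On the other hand, unstable homotopy theory allows us to choose $N_r$
with $3$-adic valuation $O(\log r)$ (Proposition \ref{prop:degree}). Letting
$r\to\infty$ proves the theorem.

We mention the closest earlier work. Families of Seidel maps were considered by
Lalonde--McDuff \cite{LM} and Savelyev \cite{Savelyev}, and shift operators in
algebraic $K$-theoretic curve counting are discussed in \cite{Okounkov}.
Abouzaid--McLean--Smith \cite{AMS} used moduli spaces of sections in generalized
cohomology to prove additive splitting theorems; see also \cite{BPX}. The
nearest analogue of Theorem \ref{thm:main} is Lagrangian.
Abouzaid--Courte--Guillermou--Kragh \cite{ACGK}, following \cite{AK}, proved
that the stable Gauss map of a closed exact Lagrangian in a cotangent bundle
vanishes on homotopy groups. Their proof uses generating functions, which are
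not available on a general closed symplectic manifold. The use of Bernoulli
denominators in Riemann--Roch goes back to \cite{MK,AH}. A single value of $r$
gives only a congruence of that classical kind, and the vanishing in Theorem
\ref{thm:main} requires infinitely many.

The method has definite limits. It does not treat $m\le2$ or fibres containing
holomorphic spheres, and it gives no obstruction to the existence of a single
symplectic form (see \S\ref{subsec:remarks}).

In \S\ref{sec:fibration} we describe the cohomology of the fibration. In
\S\ref{sec:shift} we construct and compute the shift operators. In
\S\ref{sec:rigidity} we prove the three theorems.

\subsection{Notation}
Cohomology has rational coefficients, except that classes of symplectic forms
are real.
\begin{itemize}
\item $K^0$: complex topological $K$-theory;
\item $\PP^r$: complex projective space; $\Sigma$: reduced suspension;
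\item $[X,Y]$: based homotopy classes of maps;
\item $B_i$: Bernoulli numbers, defined by $t/(e^t-1)=\sum_{i\ge0}B_it^i/i!$;
\item $\ord_3$: the $3$-adic valuation on $\Q$.
\end{itemize}

\section{Symplectic Fibrations over Spheres}\label{sec:fibration}

\subsection{Hypotheses on the Fibre}
Let $(M,\omega)$ be a closed connected symplectic manifold of dimension $2n$,
and put $G=\pi_1(M)$. We assume:
\begin{enumerate}
\item $[\omega]$ is aspherical, so that it vanishes on $\pi_2(M)$;
\item $\ch(TM)$ is the pull-back of a class $a=\sum_k a_k$ with
$a_k\in H^{2k}(K(G,1))$.
\end{enumerate}
These conditions hold for any symplectic form on an aspherical manifold. They
pass to products. By the adjunction formula they also pass to connected
symplectic hypersurfaces dual to a multiple of $[\omega]$. Thus they hold for
smooth ample divisors in abelian varieties, which are usually not aspherical
manifolds.

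\subsection{Cohomology of the Total Space}
Let $\pi\colon P\to S^m$, $m\ge3$, be a smooth fibre bundle with structure group
the symplectomorphism group of $M$. We identify $M$ with the fibre over a base
point $*$. Choose a complex structure $J$ on the vertical tangent bundle $T$
compatible with the fibrewise symplectic forms. Since $m\ge3$, we have
$\pi_1(P)=G$, and $\pi_2(M)\to\pi_2(P)$ is onto. Let $\rho\colon P\to K(G,1)$ be
the classifying map.

\begin{lemma}\label{lem:Omega}
There is a closed $2$-form $\Omega$ on $P$ which restricts to the symplectic
form on each fibre. Both $[\Omega]$ and $c_1(T)$ vanish on $\pi_2(P)$.
\end{lemma}

\begin{proof}
The obstruction to extending a class from $M$ to $P$ is the Wang homomorphism
$\theta$, a derivation of $H^*(M;\R)$ of degree $1-m$. If $m>3$, then
$\theta[\omega]=0$ for degree reasons. If $m=3$, then $\theta[\omega]$ is a
scalar, and it vanishes because
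$0=\theta([\omega]^{n+1})=(n+1)\theta([\omega])[\omega]^n$. So $[\omega]$
extends, and Thurston's patching argument \cite[\S6.1]{MSintro} gives $\Omega$.
The last assertion holds on $\pi_2(M)$, hence on $\pi_2(P)$.
\end{proof}

In particular $P$ is a Hamiltonian fibration. Lalonde and McDuff \cite{LM}
proved that, for every Hamiltonian fibration over a sphere, the restriction map
$H^*(P)\to H^*(M)$ is onto. (If $M$ is aspherical, this is clear from the map
$\rho$.) Let $u\in H^m(S^m)$ be the orientation class. By the Leray--Hirsch
theorem, the kernel of the restriction map is $\pi^*u\cdot H^*(P)$. Hence we
can write
\begin{equation}\label{eq:chT}
\ch(T)=\rho^*a+\pi^*u\cdot\eta,\qquad
\eta=\sum_k\eta_k,\quad \eta_k\in H^{2k-m}(P).
\end{equation}
We put
\[
\delta_k=\eta_k|_M\in H^{2k-m}(M),\qquad \delta=\sum_k\delta_k.
\]
Note that $\delta_k=0$ for $k\le1$. Since $u^2=0$, the class
$\pi^*u\cdot\eta_k$ vanishes if $\delta_k$ does. To prove Theorem
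\ref{thm:main}, it therefore suffices to show that $\delta_k=0$ for odd
$k\ge3$.

\section{Shift Operator}\label{sec:shift}

\subsection{Families of Rotating Spheres}
Fix $r\ge0$. The blow-up $C_r$ of $\PP^{r+1}$ at its base point is a
$\PP^1$-bundle over $\PP^r$. It is the $r$th approximation to the Borel
construction for the rotation of $\PP^1$. Put
\[
W=S^{m-2}\times\PP^r,\qquad C=S^{m-2}\times C_r .
\]
The $\PP^1$-bundle $C\to W$ has two disjoint sections. The section $s_\infty$ is
given by the exceptional divisor, and $s_0$ by a hyperplane missing the base
point. Let $\sigma\in H^{m-2}(S^{m-2})$ be the orientation class, let
$z\in H^2(\PP^r)$ be the hyperplane class, and let $x\in H^2(C)$ be the class
dual to $s_0(W)$. Then $x$ is the pull-back of the hyperplane class of
$\PP^{r+1}$, and
\begin{equation}\label{eq:x}
s_\infty^*x=0,\qquad s_0^*x=z=s_0^*c_1(T_{C/W}),\qquad x^2=zx .
\end{equation}

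We say that a map $h\colon\Sigma\PP^{r+1}\to S^3$ has \emph{degree} $N$ if its
restriction to $\Sigma\PP^1=S^3$ does. Given such a map, consider the composite
\[
f\colon C\longrightarrow S^{m-2}\wedge\PP^{r+1}
=\Sigma^{m-3}\Sigma\PP^{r+1}\xrightarrow{\ \Sigma^{m-3}h\ }S^m .
\]
With a suitable orientation of $S^{m-2}$ we have
\begin{equation}\label{eq:fu}
f^*u=N\sigma x .
\end{equation}
The map $f$ takes the value $*$ on $s_\infty(W)$, and also over the base point
of $S^{m-2}$. After a homotopy we may assume that $f$ is smooth and equals $*$
on $s_\infty(W)$ and on $\overline U\times C_r$, where $U\subset S^{m-2}$ is a
small open disc.

\subsection{Moduli Space of Sections}
The $\Omega$-orthogonal complement of $T$ is a connection on $P$. For $w\in W$,
let $C_w$ be the fibre of $C$ over $w$. Consider smooth maps $v\colon C_w\to P$
with $\pi\circ v=f|_{C_w}$, and let $\nabla v\in\Omega^1(C_w,v^*T)$ be the
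vertical part of $dv$. Let $\nu$ be a smooth section, over the compact manifold
$f^*P$, of the bundle of antilinear maps $T_{C/W}\to T$. We require that $\nu$
vanish over $\overline U\times C_r$. Let $\cM$ be the space of pairs $(w,v)$
satisfying
\begin{equation}\label{eq:CR}
(\nabla v)^{0,1}(c)=\nu(c,v(c))\qquad\text{for all }c\in C_w .
\end{equation}
Let $\cC=C\times_W\cM$ be the universal curve. We have evaluation maps
\[
\ev\colon\cC\to P,\qquad \ev_0\colon\cM\to P,\qquad
\ev_\infty\colon\cM\to W\times M,
\]
where $\ev_0(w,v)=v(s_0(w))$ and $\ev_\infty(w,v)=(w,v(s_\infty(w)))$. We often
omit from the notation the pull-backs along projections and along $\ev_\infty$.
Let $\Ind(\ev^*T)\in K^0(\cM)$ be the index of the fibrewise Dolbeault operator
coupled to $\ev^*T$, and put
\[
V=\Ind(\ev^*T)-\ev_\infty^*TM .
\]

\begin{proposition}\label{prop:moduli}
For generic $\nu$ the following statements hold.
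\begin{enumerate}
\item $\cM$ is a closed smooth manifold of dimension $\dim W+2n$.
\item The part $\cM_U$ of $\cM$ over $U\times\PP^r$ consists of constant maps,
and $\ev_\infty$ maps it diffeomorphically onto $U\times\PP^r\times M$.
\item The virtual bundle $T\cM-\ev_\infty^*T(W\times M)$ has a stable complex
structure with class $V$. For the resulting orientation, $\ev_\infty$ has degree
one.
\end{enumerate}
\end{proposition}

\begin{proof}
We use the standard theory of \cite[Chapters 3, 4 and 8]{MS}. For
$w\in\overline U\times\PP^r$, equation \eqref{eq:CR} says that $v$ is a
$J$-holomorphic sphere in $M$. It is constant because $\omega$ vanishes on
$\pi_2(M)$. The linearized operator is $\bar\partial$ on a trivial bundle over
$\PP^1$, which is onto.

At any solution, the linearization in $v$ is a real Cauchy--Riemann operator
$D_v$ on $v^*T$. Its index is $2n$ by Lemma \ref{lem:Omega}. If
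$w\notin\overline U\times\PP^r$, we can vary $\nu$ arbitrarily along the graph
of $v$, which is embedded in $f^*P$. Hence the universal linearized operator is
onto at every solution. By the Sard--Smale theorem, $\cM$ is a manifold of the
stated dimension for generic $\nu$, and (2) holds.

We next prove compactness. The vertical and horizontal spaces are
$\Omega$-orthogonal, and the horizontal part of $dv$ is the lift of $df$.
Therefore $v^*\Omega$ differs from $\omega(\nabla v,\nabla v)$ by a uniformly
bounded $2$-form. By Lemma \ref{lem:Omega} we have $\int_{C_w}v^*\Omega=0$.
Since $(\nabla v)^{0,1}$ is uniformly bounded too, the energy identity gives a
uniform bound on $\int_{C_w}|\nabla v|^2$. If $|\nabla v|$ were unbounded on a
sequence of solutions, rescaling and removal of singularities would produce a
non-constant $J$-holomorphic sphere in a fibre of $P$. There is no such sphere.
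So the derivatives are uniformly bounded, and elliptic estimates show that $\cM$
is compact. This proves (1).

The tangent space of $\cM$ is the kernel of a surjective operator on
$T_wW\oplus\Gamma(v^*T)$ whose restriction to the second summand is $D_v$. Thus
$T\cM-TW$ is the real index bundle of the family $D_v$. The linear homotopy from
$D_v$ to its complex-linear part identifies this with $\Ind(\ev^*T)$. Over
$\cM_U$ the homotopy is constant, so $\ev_\infty$ preserves orientation there.
Since $W\times M$ is connected, (2) shows that the degree is one.
\end{proof}

\subsection{Shift Operator and Seidel Element}
By Proposition \ref{prop:moduli}, the map $\ev_\infty$ has a Gysin homomorphism
$\ev_{\infty!}\colon K^0(\cM)\to K^0(W\times M)$. The differentiable
Riemann--Roch theorem \cite{AH} states that
\begin{equation}\label{eq:RR}
\ch(\ev_{\infty!}\xi)=\ev_{\infty*}\bigl(\ch(\xi)\Td(V)\bigr).
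\end{equation}

\begin{definition}[shift operator]
The \emph{shift operators} associated to $f$ are
\begin{align*}
\bS&=\ev_{\infty*}\circ\ev_0^*\colon H^*(P)\to H^*(W\times M),\\
\bS^K&=\ev_{\infty!}\circ\ev_0^*\colon K^0(P)\to K^0(W\times M).
\end{align*}
We call $S^K=\bS^K(1)$ the \emph{$K$-theoretic Seidel element}.
\end{definition}

As in \cite[\S3]{Iritani}, a class is carried from $0$ to $\infty$ through the
space of sections. The class $z$ plays the role of the equivariant parameter of
the rotation, taken modulo $z^{r+1}$.

\begin{lemma}\label{lem:pullback}
For $b\in H^*(K(G,1))$ and $\beta\in H^*(P)$, we have in $H^*(\cC)$
\[
\ev^*(\rho^*b+\pi^*u\cdot\beta)=(\rho^*b)|_M+Nx\sigma\cdot\beta|_M .
\]
\end{lemma}

\begin{proof}
The ring $H^*(\cC)$ is free over $H^*(\cM)$ with basis $1,x$. Restricting to the
section $s_\infty$ and using \eqref{eq:x}, we see that for any
$\alpha\in H^*(P)$ there is a unique $\bar\alpha\in H^*(\cM)$ with
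\[
\ev^*\alpha=\alpha|_M+x\bar\alpha .
\]

The projection $\cC\to\cM$ is an isomorphism on the fundamental group of each
component. Hence $\rho\circ\ev\colon\cC\to K(G,1)$ factors through $\cM$ up to
homotopy, and $\bar\alpha=0$ for $\alpha=\rho^*b$.

By \eqref{eq:fu} and \eqref{eq:x},
\[
\ev^*(\pi^*u\cdot\beta)=N\sigma x\,(\beta|_M+x\bar\beta)
=Nx\,(\sigma\cdot\beta|_M+z\sigma\bar\beta).
\]
The class $\bar\beta$ restricts to zero on $\cM_U$, since $\cM_U$ consists of
constant maps. The class $\sigma$ has a representative with compact support in
$U$. Therefore $\sigma\bar\beta=0$.
\end{proof}

The next formula is the main property of the shift operator that we need.

\begin{theorem}\label{thm:Seidel}
With $g_k$ as in \eqref{eq:g}, we have in $H^*(W\times M)$
\[
\ch(S^K)=1-N\sum_{k\ge2}\sigma\,\delta_k\,g_k(z).
\]
\end{theorem}

\begin{proof}
By \eqref{eq:chT} and Lemma \ref{lem:pullback},
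\[
\ch(\ev^*T)=\ch(TM)+Nx\sigma\delta .
\]
The families index theorem \cite{AS} computes $\ch\Ind(\ev^*T)$ as the fibre
integral of $\ch(\ev^*T)\Td(T_{C/W})$. The fibre integral of $\Td(T_{C/W})$ is
$1$, because the index of the trivial line bundle is the trivial line bundle. By
\eqref{eq:x}, the fibre integral of $x\Td(T_{C/W})$ is
$s_0^*\Td(T_{C/W})=z/(1-e^{-z})$. Hence
\[
\ch(V)=N\sigma\delta\,\frac{z}{1-e^{-z}}
=N\sum_{k\ge2}\sum_{i\ge0}(-1)^iB_i\,\sigma\delta_k\,\frac{z^i}{i!}.
\]
The class $\sigma\delta_kz^i$ has degree $2(i+k-1)$, so it contributes to
$\ch_{i+k-1}(V)$. The expansion
\[
\log\frac{t}{1-e^{-t}}=-\sum_{j\ge1}\frac{B_j}{j}\,\frac{t^j}{j!}
\]
gives $\Td(V)=\exp\bigl(-\sum_{j\ge1}(B_j/j)\ch_j(V)\bigr)$. Since $\sigma^2=0$,
only the constant and linear terms of the exponential survive:
\[
\Td(V)=1-N\sum_{k\ge2}\sigma\delta_k\,g_k(z).
\]
This class is pulled back along $\ev_\infty$, which has degree one. The theorem
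follows from \eqref{eq:RR} and the projection formula.
\end{proof}

\subsection{Relation to the $\hGamma$-Class}
This subsection is not used in the proofs. Restricting Lemma \ref{lem:pullback}
to $s_0$ and using \eqref{eq:Gamma}, we find, with real coefficients,
\[
\bS\,\hGamma(T)=\hGamma(TM)
\Bigl(1+Nz\sigma\sum_{k\ge2}(-1)^k(k-1)!\,\zeta(k)\,\delta_k\Bigr).
\]
Thus Theorem \ref{thm:Novikov} says that the shift operator takes the Gamma
class to the Gamma class. This is an analogue of the invariance proved in
\cite[\S3.5]{Iritani} for torus actions. Theorem \ref{thm:main} is the same
statement for the factor of $\hGamma$ which involves the odd zeta values.

The series $g_k$ is tied to the same zeta values. For odd $k\ge3$ there is a
classical asymptotic expansion
\[
\sum_{j\ge1}\frac{j^{k-1}}{e^{jz}-1}\ \sim\
\frac{(k-1)!\,\zeta(k)}{z^k}-\frac{g_k(z)}{z}\qquad(z\to+0),
\]
obtained by the Mellin transform. The leading term belongs to the Gamma class,
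and the remaining terms belong to the Seidel element.

\section{Rigidity Theorem}\label{sec:rigidity}

\subsection{Maps of Small Degree}
Theorem \ref{thm:Seidel} is useful only if we can control the degree $N$.
Extending a map to $\Sigma\PP^{r+1}$ one cell at a time gives a bound on
$\ord_3N$ which is linear in $r$, and this is too weak for us. We use instead the
following theorem of Cohen, Moore and Neisendorfer. See \cite{CMN} for $p>3$ and
\cite{Neisendorfer} for $p=3$. The resulting exponent for the homotopy groups of
$S^3$ was first obtained by Selick \cite{Selick}.

\begin{theorem}[\cite{CMN,Neisendorfer}]\label{thm:CMN}
Let $p$ be an odd prime and let $l\ge1$. After localization at $p$, the $p$th
power map of the double loop space $\Omega^2S^{2l+1}$ factors through $S^{2l-1}$
up to homotopy.
\end{theorem}

We need only the case $p=3$, $l=1$.

\begin{lemma}\label{lem:stunted}
Let $j\ge1$ and $Q=\PP^{2j}/\PP^j$. Then $[Q,S^3]$ is a finite abelian group, and
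its $3$-primary part is annihilated by $3$.
\end{lemma}

\begin{proof}
Let $c\ge3$, and consider a finite complex whose cells, apart from the base
point, have dimensions between $c$ and $2c-1$. By the Freudenthal suspension
theorem its attaching maps desuspend one after another. So it is homotopy
equivalent to the suspension of a complex with the same cells, each lowered in
dimension by one.

The cells of $Q$ have dimensions between $2j+2$ and $4j$. We apply the above
first with $c=2j+2$ and then with $c=2j+1$. This gives $Q\simeq\Sigma^2Y$, where
$Y$ is a finite complex with cells of dimensions between $2j$ and $4j-2$. In
particular $Y$ is simply connected.

It follows that $[Q,S^3]=[Y,\Omega^2S^3]$ is abelian. Its group law agrees with
the one induced by multiplication in $S^3$. It is finite because $\pi_i(S^3)$ is
finite for $i\ge4$. Its $3$-primary part is $[Y,(\Omega^2S^3)_{(3)}]$. By Theorem
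\ref{thm:CMN}, multiplication by $3$ on this group factors through
$[Y,S^1_{(3)}]=H^1(Y;\Z_{(3)})=0$.
\end{proof}

\begin{proposition}\label{prop:degree}
For every $r\ge0$ there is a map $\Sigma\PP^{r+1}\to S^3$ of degree $N_r\ne0$
with
\[
\ord_3N_r\le\lceil\log_2(r+1)\rceil .
\]
\end{proposition}

\begin{proof}
Suppose that $h\colon\Sigma\PP^j\to S^3$ has degree $N$. Consider the cofibre
sequence
\[
Q=\PP^{2j}/\PP^j\xrightarrow{\ \partial\ }\Sigma\PP^j\longrightarrow
\Sigma\PP^{2j}.
\]
Let $d$ be the order of $h\circ\partial$ in $[Q,S^3]$. By Lemma
\ref{lem:stunted}, $d$ is finite and $\ord_3d\le1$. Let $h^d$ be the pointwise
$d$th power of $h$ in the group $S^3$. It has degree $dN$, and
$h^d\circ\partial=(h\circ\partial)^d$ is null-homotopic. Hence $h^d$ extends to
$\Sigma\PP^{2j}$.

We start from the identity of $\Sigma\PP^1$ and repeat this step
$s=\lceil\log_2(r+1)\rceil$ times. We obtain a map $\Sigma\PP^{2^s}\to S^3$ whose
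degree is non-zero and has $3$-adic valuation at most $s$. Its restriction to
$\Sigma\PP^{r+1}$ is the required map.
\end{proof}

\subsection{Denominators}
The series $e^z-1$ is a formal coordinate on $\Q[\![z]\!]$. So there are unique
$\gamma_{k,r}\in\Q$ such that
\[
g_k(z)=\sum_{r\ge0}\gamma_{k,r}\,(e^z-1)^r .
\]

\begin{lemma}\label{lem:denominator}
For odd $k\ge3$, the numbers $\ord_3(r!\,\gamma_{k,r})$, $r\ge0$, are not bounded
from below.
\end{lemma}

\begin{proof}
We have $(e^z-1)^r/r!=\sum_{i\ge r}S(i,r)z^i/i!$, where the Stirling numbers
$S(i,r)$ are integers. Comparing coefficients of $z^i/i!$ gives
\begin{equation}\label{eq:Stirling}
(-1)^i\,\frac{B_iB_{i+k-1}}{i+k-1}=\sum_{r=0}^iS(i,r)\,r!\,\gamma_{k,r}.
\end{equation}
Take $i=2\cdot3^s-k+1$ with $s$ large. Since $k$ is odd, both $i$ and $i+k-1$ are
positive and even. By the von Staudt--Clausen theorem, $\ord_3B_j=-1$ for every
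positive even $j$. Therefore the left-hand side of \eqref{eq:Stirling} has
valuation $-s-2$. It follows that $\ord_3(r!\,\gamma_{k,r})\le-s-2$ for some $r$.
\end{proof}

\subsection{Proofs}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose that $\delta_k\ne0$ for some odd $k\ge3$. Put $Y=S^{m-2}\times M$, and
choose $y\in H_{2k-2}(Y;\Q)$ with $\langle\sigma\delta_k,y\rangle=-1$. The group
$K^0(Y)$ is finitely generated. So there is a positive integer $\Delta$ such that
\[
\Delta\,\langle\ch(\xi),y\rangle\in\Z\qquad\text{for all }\xi\in K^0(Y).
\]
The choices of $y$ and $\Delta$ do not involve $r$.

For each $r\ge0$, we apply \S\ref{sec:shift} to the map of degree $N_r$ given by
Proposition \ref{prop:degree}. We have $W\times M=Y\times\PP^r$. By the
projective bundle theorem in $K$-theory, there are $\xi_0,\dots,\xi_r\in K^0(Y)$
such that
\[
\ch(S^K)=\sum_{l=0}^r\ch(\xi_l)\,(e^z-1)^l .
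\]
We evaluate both sides on $y$, using Theorem \ref{thm:Seidel}. For degree
reasons, only the term containing $\delta_k$ contributes to the left-hand side.
We obtain
\[
N_r\,g_k(z)\equiv\sum_{l=0}^r\langle\ch(\xi_l),y\rangle\,(e^z-1)^l
\pmod{z^{r+1}} .
\]
The coefficient of $(e^z-1)^r$ shows that $\Delta N_r\gamma_{k,r}\in\Z$. Hence
\[
\ord_3(r!\,\gamma_{k,r})\ \ge\
\lfloor r/3\rfloor-\lceil\log_2(r+1)\rceil-\ord_3\Delta
\]
for all $r\ge0$. The right-hand side is bounded from below, which contradicts
Lemma \ref{lem:denominator}. Therefore $\delta_k=0$, and $\ch_k(T)=\rho^*a_k$ for
every odd $k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Novikov}]
Here $K(G,1)=M$, and $\rho$ restricts to a map homotopic to the identity on the
fibre. Thus $(\pi,\rho)\colon P\to S^m\times M$ is a homotopy equivalence. Since
$TS^m$ is stably trivial, the Hirzebruch class of $P$ has the form
\[
L(P)=L(T)=\rho^*L(M)+\pi^*u\cdot\rho^*\ell,\qquad \ell\in H^*(M).
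\]
The Novikov conjecture for $G$ asserts that the higher signatures
$\langle L(P)\rho^*b,[P]\rangle$, $b\in H^*(M)$, are invariants of oriented
homotopy type. They vanish for $S^m\times M$, and for $P$ they equal
$\pm\langle\ell\,b,[M]\rangle$. By Poincar\'e duality, $\ell=0$.

For even $k$, the class $\ch_k$ is a universal polynomial in the components of
$L$. So $\ch_k(T)=\rho^*\ch_k(TM)$ for even $k$. Theorem \ref{thm:main} gives the
same equality for odd $k$, and hence $c(T)=\rho^*c(TM)$. Finally, a class pulled
back from $M$ has no component of degree $2n+m$, so its fibre integral in
$H^m(S^m)$ is zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:forms}]
After a small perturbation we may assume that the family is smooth. By Moser's
theorem with parameters, it makes $P=S^m\times M$ into a symplectic fibre bundle.
The classifying map $\rho$ factors through $\pr_M$. So Theorem \ref{thm:main}
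shows that $\ch_k(T)$ is pulled back from $M$ for odd $k$. Restricting to a fibre
gives $\ch_k(T)=\pr_M^*\ch_k(TM)$. The same equality holds for even $k$, because
$T$ and $\pr_M^*TM$ have the same underlying real bundle. The kernel of the Chern
character on a finite complex is the torsion subgroup, and the theorem follows.
\end{proof}

\subsection{Example}\label{subsec:example}
Let $M$ be the torus $\TT^{2n}$, with any symplectic form $\omega$. Let $\cS$ be
the space of symplectic forms in the class $[\omega]$, and let $\cJ$ be the space
of almost complex structures. The choice of a compatible structure defines a map
$\cS\to\cJ$ up to homotopy. Integrating $\ch(T)$ over $S^m$ defines a homomorphism
\[
\chi\colon\pi_m(\cJ)\longrightarrow\bigoplus_{k\text{ odd}}H^{2k-m}(\TT^{2n}).
\]
By Theorem \ref{thm:forms}, $\chi$ vanishes on the image of $\pi_m(\cS)$ for
$m\ge3$.

On the component of the constant structures, $\chi$ has a large image. Let $k$ be
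odd with $m\le2k\le2n-2$. By Bott periodicity, $\pi_{2k}(BU(n))\cong\Z$ is
detected by $\ch_k$, whereas $\pi_{2k}(BSO(2n))$ is finite. Hence there is a map
$S^{2k}\to SO(2n)/U(n)$ on which $\ch_k$ is non-zero. We compose it with
\[
S^m\times\TT^{2n}\longrightarrow S^m\times\TT^{2k-m}\longrightarrow S^{2k},
\]
where the first map is a coordinate projection and the second is a collapse of
degree one, constant on $\{*\}\times\TT^{2k-m}$. This gives an element of
$\pi_m(\cJ)$ whose image under $\chi$ is a non-zero multiple of the corresponding
monomial in $H^{2k-m}(\TT^{2n})$. Therefore, for a constant form $\omega$, the
cokernel of $\pi_m(\cS)\to\pi_m(\cJ)$ has rank at least
\[
\sum_{\substack{k\text{ odd}\\ m\le2k\le2n-2}}\binom{2n}{2k-m}.
\]

For $n=4$ and $m=3$ this number is $56$. Theorem \ref{thm:forms} applies to every
symplectic form on $\TT^8$. So no non-zero multiple of any of these $56$ families
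is even freely homotopic to a family compatible with cohomologous symplectic
forms.

\subsection{Remarks}\label{subsec:remarks}
Some hypothesis on the fibre is needed. If $E\to S^{2k}$, $k\ge2$, is a complex
vector bundle of rank $n+1$ with $c_k(E)\ne0$, then the fibre integral of
$c_1(T)^{n+k}$ on $\PP(E)$ is non-zero. In our proof, the absence of holomorphic
spheres in the fibres is what makes $\cM$ a closed manifold and $S^K$ an integral
class. The cohomology class must also be fixed in Theorem \ref{thm:forms}. Indeed,
the map $S^6\to SO(8)/U(4)$ above is a family of constant symplectic forms on
$\TT^8$ with $\ch_3(T)\ne0$.

For $m=2$, a map $\PP^{r+1}\to S^2$ has degree zero on $\PP^1$ as soon as $r\ge1$.
So the method gives no vanishing theorem for $\ch_3,\ch_5,\dots$ on Hamiltonian
loops. We expect that Theorem \ref{thm:main} holds for Hamiltonian fibrations over
all simply connected bases, but we do not prove this.

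For a fibre with holomorphic spheres, one may ask whether the shift operators of
every Hamiltonian fibration preserve the $\hGamma$-integral structure of quantum
cohomology. The results of this paper are evidence for this in a case where no
torus acts.

\end{document}
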